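\documentclass[reqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\X}{{\rm X}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\1}{\mathbf 1}
\newcommand{\LIP}{{\rm LIP}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Hs}{H^{1,p}_{\rm s}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Metric Sobolev spaces: strong density of Lipschitz functions}
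\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a complete and separable metric space with a boundedly-finite measure, the four usual definitions of the $p$-Sobolev space agree for every $p\in[1,\infty)$, and Lipschitz functions are dense in energy. We determine how far this theorem can be upgraded to convergence in norm. In every space, the distance of a Sobolev function from the Lipschitz functions equals the $L^p$-norm of a pointwise defect, up to an optimal factor $2$. The defect need not vanish: we construct a compact space on which Lipschitz functions are not dense in norm for any $p$. This solves in the negative a problem posed by Eriksson-Bique and Poggi-Corradini and by Ambrosio, Ikonen, Lu\v{c}i\'c and Pasqualetto.

We then settle the question for weighted Banach spaces. Given a separable Banach space $\B$ and $p\in[1,\infty)$, norm density holds for every measure on $\B$ if and only if both $\B$ and $\B^*$ have the Radon--Nikod\'ym property.
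\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{General overview}
\subsubsection{The Euclidean model and its metric counterpart}
A Sobolev function on $\R^n$ can be described by smooth approximation, by integration by parts, or by its behaviour along curves. That these descriptions agree is classical \cite{MS}, and the approximation takes place in the Sobolev norm.

Each description has a version on a metric measure space $(\X,\sfd,\mm)$. Relaxation gives the space $H^{1,p}(\X)$ \cite{Ch,AGS13}, derivations give $W^{1,p}(\X)$ \cite{DM}, test plans give $B^{1,p}(\X)$ \cite{AGS13,AGS14}, and the modulus gives $N^{1,p}(\X)$ \cite{Sha}. Building on these works and on \cite{EB}, Ambrosio, Ikonen, Lu\v{c}i\'c and Pasqualetto \cite[Theorem 7.1]{AILP} proved that
\begin{equation}\label{eq:four}
H^{1,p}(\X)=W^{1,p}(\X)=B^{1,p}(\X)=N^{1,p}(\X)\quad\text{for every }p\in[1,\infty),
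\end{equation}
with a common minimal gradient $|Df|$.

In one respect \eqref{eq:four} says less than its Euclidean model. It provides Lipschitz functions $f_n\to f$ whose slopes converge to $|Df|$, but it does not say that $|D(f-f_n)|$ is small. Let $\Hs(\X)$ be the \emph{norm} closure in $W^{1,p}(\X)$ of the Lipschitz functions with bounded support. The full analogue of the Euclidean theorem would be
\begin{equation}\label{eq:five}
\Hs(\X)=H^{1,p}(\X)=W^{1,p}(\X)=B^{1,p}(\X)=N^{1,p}(\X).
\end{equation}

\subsubsection{Brief history of the strong density problem}
The identity \eqref{eq:five} is known in the following cases.
\begin{itemize}
\item The space is doubling and supports a Poincar\'e inequality \cite{Ch,Sha}.
\item $p>1$ and $W^{1,p}(\X)$ is reflexive \cite[Section 7.2]{AILP}. This covers metrically doubling spaces \cite{ACD} and weighted reflexive Banach spaces \cite{Sav,PR}. Reflexivity is studied further in \cite{AILP2}.
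\item The space has finite Hausdorff dimension, and $p\in[1,\infty)$ is arbitrary \cite{EBS}.
\end{itemize}
Without such assumptions, Eriksson-Bique and Poggi-Corradini \cite{EBPC} showed that \emph{continuous} functions are dense in norm. Whether \eqref{eq:five} always holds is stated as an open problem in \cite[Section 1]{EBPC} and at the end of \cite[Section 7.2]{AILP}. To our knowledge it has remained open. In \cite{AILP} it is also noted that no separable non-reflexive Sobolev space of exponent $p>1$ was known.

\subsection{Contents of this work}
We prove three results, each for the whole range $p\in[1,\infty)$. They use \eqref{eq:four} as an input. Section \ref{sec:prel} collects the background, and every later section closes with notes on the origin of its ideas.

\paragraph{Section \ref{sec:defect}.}
We strengthen the approximation contained in \eqref{eq:four}, with no additional hypothesis (Theorem \ref{thm:approx}). If $\Theta(f)$ denotes the essential infimum of the functions $|D(f-g)|$ with $g$ Lipschitz, we obtain
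\[
\|\Theta(f)\|_{L^p(\mm)}\leq\dist\big(f,\Hs(\X)\big)\leq2\,\|\Theta(f)\|_{L^p(\mm)}.
\]
Both constants are optimal. In particular, \eqref{eq:five} is equivalent to the pointwise condition $\Theta\equiv0$.

\paragraph{Section \ref{sec:example}.}
We show that
\[
\textit{the identity \eqref{eq:five} fails on a compact metric measure space, for every }p\in[1,\infty)
\]
(Theorem \ref{thm:example}). The example also shows that three of the results above are sharp. Its Sobolev spaces are separable, so reflexivity cannot be weakened to separability. Its covering numbers exceed polynomial growth by as little as one wishes, so the finite dimension in \cite{EBS} cannot be replaced by any superpolynomial covering bound. Finally, continuity in \cite{EBPC} cannot be improved to any prescribed modulus of continuity.

\paragraph{Section \ref{sec:Banach}.}
For a separable Banach space $\B$ we prove that
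\[
\textit{\eqref{eq:five} holds for every measure on }\B\iff\B\textit{ and }\B^*\textit{ have the Radon--Nikod\'ym property}
\]
(Theorem \ref{thm:Banach}). In that case, for finite measures, even smooth cylindrical functions are dense in norm. The positive part was known for reflexive $\B$ and $p>1$. It now includes $p=1$, as well as non-reflexive spaces such as the James space. The negative part applies for instance to $\ell^1$, $c_0$, $L^1(0,1)$ and $C([0,1])$.

\section{Preliminaries}\label{sec:prel}
We recall the part of the Sobolev calculus that we need, in the notation of \cite{AILP}. We then introduce the parameter space shared by all our examples.

\subsection{Sobolev calculus}
A \textbf{metric measure space} $(\X,\sfd,\mm)$ is a complete separable metric space with a Borel measure $\mm\geq0$ that is finite on bounded sets. We write $\LIP_{bs}(\X)$ for the Lipschitz functions with bounded support, $\lip_a(g)(x)\coloneqq\inf_{r>0}\Lip(g;B_r(x))$ for the \textbf{asymptotic slope}, and $\ell(\gamma)$ for the length of a curve. Throughout, $p\in[1,\infty)$ and $q$ is the conjugate exponent.

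A family of curves is \textbf{$p$-negligible} if some $p$-integrable Borel function $\rho\colon\X\to[0,\infty]$ has infinite integral along each of its members. A function $f\in L^p(\mm)$ belongs to $W^{1,p}(\X)$ if there are a representative $\bar f$ and a $p$-integrable Borel function $\rho\geq0$ such that $|\bar f(\gamma_1)-\bar f(\gamma_0)|\leq\int_\gamma\rho\,\d s$ for all non-constant rectifiable curves outside a $p$-negligible family. The $\mm$-a.e.\ smallest $\rho$ is denoted by $|Df|$, and $\|f\|_{W^{1,p}(\X)}^p\coloneqq\int|f|^p+|Df|^p\,\d\mm$. This is the Newtonian definition. It depends on $\sfd$ only through the topology and the lengths of curves.

We use \eqref{eq:four} in the following form.

\begin{theorem}[Density in energy {\cite{EB}, \cite[Theorem 7.1 and Lemma 5.4]{AILP}}]\label{thm:energy}
Let $(\X,\sfd,\mm)$ be a metric measure space and $f\in W^{1,p}(\X)$. Then there is $(f_n)_n\subseteq\LIP_{bs}(\X)$ such that $f_n\to f$ and $\lip_a(f_n)\to|Df|$ in $L^p(\mm)$.
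\end{theorem}

The following facts are standard, see \cite[Sections 6 and 7]{AILP} and \cite[Chapters 6 and 7]{HKST}.
\begin{itemize}
\item[(P1)] $W^{1,p}(\X)$ is a Banach space, and $f\mapsto|Df|$ is pointwise a.e.\ a seminorm. Lipschitz functions satisfy $|Dg|\leq\lip_a(g)$. If $\psi$ is bounded and Lipschitz, then $|D(\psi f)|\leq|\psi||Df|+\lip_a(\psi)|f|$.
\item[(P2)] If $f_n\to f$ and $G_n\to G$ in $L^p(\mm)$, with $|Df_n|\leq G_n$, then $f\in W^{1,p}(\X)$ and $|Df|\leq G$.
\item[(P3)] Along every unit-speed curve outside a $p$-negligible family, $\bar f$ is absolutely continuous and its derivative is bounded in absolute value by $|Df|$.
\end{itemize}

\begin{lemma}[Upper and lower bounds via curves]\label{lem:curves}
Let $(\X,\sfd,\mm)$ be a metric measure space, with $\mm$ concentrated on a compact set $C$. Let $u\colon C\to\R$ be continuous.
\begin{itemize}
\item[\rm i)] If $|u(\gamma_1)-u(\gamma_0)|\leq L\,\ell(\gamma)$ for every curve $\gamma$ in $C$, then $u\in W^{1,p}(\X)$ and $|Du|\leq L$.
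\item[\rm ii)] Let $\pi$ be a probability measure on rectifiable curves $\gamma\colon[0,r]\to C$ such that $\int\!\int_\gamma\rho\,\d s\,\d\pi\leq c\int\rho\,\d\mm$ for every Borel $\rho\geq0$. If $u\in W^{1,p}(\X)$, then
\[
\int|u(\gamma_r)-u(\gamma_0)|\,\d\pi(\gamma)\leq c\int|Du|\,\d\mm.
\]
\end{itemize}
\end{lemma}
\begin{proof}
A non-constant curve that leaves $C$ has positive length in the null set $\X\setminus C$. Such curves therefore form a $p$-negligible family, which gives i).

In ii), every $p$-negligible family is $\pi$-null, since $L^p(\mm)\subseteq L^1(\mm)$. Moreover, $\pi$-a.e.\ curve has zero length in a Borel null set containing $\{u\neq\bar u\}$. Hence, along the unit-speed parametrization of $\pi$-a.e.\ non-constant curve, $u$ and $\bar u$ are continuous and agree a.e., so they agree everywhere. It follows that $|u(\gamma_r)-u(\gamma_0)|\leq\int_\gamma|Du|\,\d s$ for $\pi$-a.e.\ $\gamma$, and we integrate.
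\end{proof}

\subsection{Hilbert cubes}\label{ss:cube}
Given positive numbers $r_k$ with $r_1=1$ and $r_{k+1}\leq r_k/3$, we consider the compact space
\[
Q\coloneqq\prod_{k\geq1}[0,r_k]
\]
with the product $\lambda$ of the normalized Lebesgue measures. We set
\[
x_k(t)\coloneqq t_1+\dots+t_k,\qquad x_\infty(t)\coloneqq\sum_{k\geq1}t_k.
\]
These are continuous functions with values in $[0,2]$. Let $t^{n,s}$ be the point obtained from $t$ by replacing $t_n$ with $s\in[0,r_n]$, and let $\Delta_nu(t)\coloneqq u(t^{n,r_n})-u(t^{n,0})$. Fubini's theorem gives
\begin{equation}\label{eq:Fubini}
\int\!\!\!\int_0^{r_n}\rho(t^{n,s})\,\d s\,\d\lambda(t)=r_n\int\rho\,\d\lambda\quad\text{for every Borel }\rho\geq0.
\end{equation}

\subsection{List of symbols}
\begin{tabular}{p{2.4cm}p{11cm}}
$\Hs(\X)$ & norm closure of $\LIP_{bs}(\X)$ in $W^{1,p}(\X)$\\
$(Q,\lambda)$ & Hilbert cube with sides $r_k$, and its product measure\\
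$x_k$, $x_\infty$ & partial sums and total sum of the coordinates of $Q$\\
$\Delta_nu$ & increment of $u$ along the $n$-th side of $Q$
\end{tabular}

\section{Approximation in norm}\label{sec:defect}
There is an evident pointwise obstruction to approximating a Sobolev function in norm. In this section we show that it is the only one.

\subsection{The defect of a Sobolev function}
\begin{definition}[Defect]
Let $(\X,\sfd,\mm)$ be a metric measure space and $f\in W^{1,p}(\X)$. The \textbf{defect} of $f$ is the essential infimum
\[
\Theta(f)\coloneqq\bigwedge\big\{|D(f-g)|\;\big|\;g\in\LIP_{bs}(\X)\big\}\in L^p(\mm)^+.
\]
\end{definition}

The competitor $g$ may change from place to place, and it need not be close to $f$. The next lemma removes both freedoms.

\begin{lemma}[Gluing]\label{lem:glue}
Let $(\X,\sfd,\mm)$ be a metric measure space and $f\in W^{1,p}(\X)$. Let $A_0,\dots,A_N$ be a Borel partition of $\X$, let $g_0,\dots,g_N\in\LIP_{bs}(\X)$, and let $\varepsilon>0$. Then there is $h\in\LIP_{bs}(\X)$ such that
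\[
\|h-f\|_{L^p(\mm)}+\sum_{i=0}^N\big\|\1_{A_i}\big(\lip_a(h-g_i)-|D(f-g_i)|\big)\big\|_{L^p(\mm)}<\varepsilon.
\]
\end{lemma}
\begin{proof}
Set $G_i\coloneqq|D(f-g_i)|$ and $H\coloneqq\sum_j\big(G_j+2\,\lip_a(g_j)\big)\in L^p(\mm)$. Theorem \ref{thm:energy}, applied to $f-g_i$, gives $h_{i,n}\in\LIP_{bs}(\X)$ with $h_{i,n}\to f$ and $\lip_a(h_{i,n}-g_i)\to G_i$ in $L^p(\mm)$.

The measure $H^p\mm$ is finite, so there are compact sets $K_i\subseteq A_i$ with $\sum_i\|\1_{A_i\setminus K_i}H\|_{L^p(\mm)}<\varepsilon$. These sets lie at positive distance from each other. Hence there is a Lipschitz partition of unity $\psi_0,\dots,\psi_N$ with $\psi_i=1$ in a neighbourhood of $K_i$. Define $h_n\coloneqq\sum_j\psi_jh_{j,n}\in\LIP_{bs}(\X)$, so that $h_n\to f$ in $L^p(\mm)$.

Since $\sum_j\psi_j=1$, we have
\[
h_n(y)-h_n(z)=\sum_j\psi_j(y)\big(h_{j,n}(y)-h_{j,n}(z)\big)+\sum_j\big(\psi_j(y)-\psi_j(z)\big)\big(h_{j,n}(z)-h_{0,n}(z)\big).
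\]
Consequently,
\[
\lip_a(h_n-g_i)\leq\lip_a(g_i)+\sum_j\lip_a(h_{j,n})+\sum_j\Lip(\psi_j)|h_{j,n}-h_{0,n}|\leq H+e_n,
\]
where $0\leq e_n\to0$ in $L^p(\mm)$. As $0\leq G_i\leq H$, we get $|\lip_a(h_n-g_i)-G_i|\leq H+e_n$. On $K_i$ we have the better information $\lip_a(h_n-g_i)=\lip_a(h_{i,n}-g_i)$. Thus $h\coloneqq h_n$ works for $n$ large.
\end{proof}

\begin{theorem}[Refined approximation by Lipschitz functions]\label{thm:approx}
Let $(\X,\sfd,\mm)$ be a metric measure space and $p\in[1,\infty)$. Let $f\in W^{1,p}(\X)$ and let $E\subseteq\X$ be Borel. Then there is $(f_n)_n\subseteq\LIP_{bs}(\X)$ such that, in $L^p(\mm)$,
\[
f_n\to f,\qquad\1_{\X\setminus E}\big(\lip_a(f_n)-|Df|\big)\to0,\qquad\1_E\big(|D(f-f_n)|-2\,\Theta(f)\big)^+\to0.
\]
\end{theorem}
\begin{proof}
Since $\mm$ is $\sigma$-finite, there is $(g_i)_{i\geq1}\subseteq\LIP_{bs}(\X)$ such that $\Theta(f)=\inf_iG_i$ a.e., where $G_i\coloneqq|D(f-g_i)|$. Fix $\varepsilon>0$. By dominated convergence, $G\coloneqq\min_{1\leq i\leq N}G_i$ satisfies $\|G-\Theta(f)\|_{L^p(\mm)}<\varepsilon$ for some $N$.

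Split $E$ into Borel sets $A_1,\dots,A_N$ with $G=G_i$ on $A_i$. Put $A_0\coloneqq\X\setminus E$ and $g_0\coloneqq0$, and take $h$ from Lemma \ref{lem:glue}. Then $h-f$ and $\1_{\X\setminus E}(\lip_a(h)-|Df|)$ have $L^p$-norm less than $\varepsilon$. On $A_i$, with $i\geq1$,
\[
|D(f-h)|\leq G_i+\lip_a(h-g_i)\leq2G+\big|\lip_a(h-g_i)-G_i\big|.
\]
Hence $\1_E(|D(f-h)|-2\Theta(f))^+$ has $L^p$-norm less than $3\varepsilon$. We conclude by taking $\varepsilon=1/n$.
\end{proof}

The case $E=\varnothing$ is Theorem \ref{thm:energy}. For $E=\{\Theta(f)=0\}$ we get $|D(f-f_n)|\to0$ in $L^p(\mm|_E)$. No larger set has this property, up to null sets, because $|D(f-f_n)|\geq\Theta(f)$. This last inequality and the case $E=\X$ give the following.

\begin{corollary}[Distance from the Lipschitz functions]\label{cor:dist}
Let $(\X,\sfd,\mm)$ be a metric measure space, $p\in[1,\infty)$ and $f\in W^{1,p}(\X)$. Then
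\[
\|\Theta(f)\|_{L^p(\mm)}\leq\inf_{g\in\LIP_{bs}(\X)}\|f-g\|_{W^{1,p}(\X)}\leq2\,\|\Theta(f)\|_{L^p(\mm)}.
\]
In particular, $\Hs(\X)=\{f\in W^{1,p}(\X)\mid\Theta(f)=0\}$.
\end{corollary}

\subsection{Bibliographical notes}
Joining approximating sequences by cut-off functions is a standard device in relaxation theory. In the metric setting it appears in \cite[Lemma 4.4]{AGS14}. Lemma \ref{lem:glue} applies it to the shifted functions $f-g_i$.

\section{Failure of strong density}\label{sec:example}
Consider a circle with a small gap. The arc-length parameter has gradient $1$, while a function with moderate Lipschitz constant takes almost the same value at the two ends of the arc. The space below contains such arcs through every point, with relative gaps tending to zero. A single Sobolev function grows at unit rate along all of them.

\subsection{A compact counterexample}
\begin{theorem}[Lipschitz functions need not be dense]\label{thm:example}
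Let $\eta\colon[0,\infty)\to[0,\infty)$ be non-decreasing and let $\kappa\colon(0,1)\to(0,\infty)$, with $\eta(r)\to0$ and $\kappa(r)\to\infty$ as $r\to0$. Then there are a compact metric space $(\X,\sfd)$, a fully supported probability measure $\mm$ and $f\in C(\X)$ such that the following hold for every $p\in[1,\infty)$.
\begin{itemize}
\item[\rm i)] $f\in W^{1,p}(\X)$, and
\begin{equation}\label{eq:oneplus}
|D(f-g)|=1+|Dg|\quad\mm\text{-a.e.}
\end{equation}
for every $g\in W^{1,p}(\X)$ that is Lipschitz, or that satisfies $|g(x)-g(y)|\leq C\eta(\sfd(x,y))$ for some constant $C$. In particular, $\Theta(f)=|Df|=1$ and $\Hs(\X)\neq W^{1,p}(\X)$.
\item[\rm ii)] $W^{1,p}(\X)$ is separable and contains an isomorphic copy of $\ell^1$. Hence it is not reflexive.
\item[\rm iii)] For all small $r$, the space $\X$ can be covered by at most $r^{-\kappa(r)}$ sets of diameter at most $r$.
\end{itemize}
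\end{theorem}

For instance, with $\eta(r)=1/\log(e+1/r)$ the H\"older continuous Sobolev functions are not dense.

\begin{proof}
{\bf Step 1.} \emph{The space.} Starting from $r_1=1$, choose $r_{k+1}\leq r_k/3$ so small that
\begin{equation}\label{eq:rk}
\eta(r_{k+1})+r_{k+1}\leq r_k/k\qquad\text{and}\qquad\kappa\geq2(k+1)\ \text{ on }(0,r_{k+1}).
\end{equation}
On the cube $Q$ of Section \ref{ss:cube} define two distances:
\[
\sfd_0(s,t)\coloneqq\sup_k|x_k(s)-x_k(t)|,\qquad
\sfd(s,t)\coloneqq\sup_k\,\min\big\{|x_k(s)-x_k(t)|,\,r_{k+1}\big\}.
\]
Since $\sfd\leq\sfd_0\leq\sum_k|s_k-t_k|$ and $Q$ is compact, both induce the product topology. We take $(\X,\sfd,\mm)\coloneqq(Q,\sfd,\lambda)$ and $f\coloneqq x_\infty$.

Each $x_k$ is $(2/r_{k+1})$-Lipschitz for $\sfd$. Changing $t_n$ does not affect $x_1,\dots,x_{n-1}$, and so
\begin{equation}\label{eq:gap}
\sfd(t^{n,0},t^{n,r_n})\leq r_{n+1}.
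\end{equation}
Let $k\geq2$ and $r_{k+1}\leq r<r_k$. Dividing the range of each of $x_1,\dots,x_{k-1}$ into intervals of length at most $r$, we cover $Q$ by at most $(3/r)^{k-1}\leq r^{-2k}\leq r^{-\kappa(r)}$ sets of $\sfd$-diameter at most $r$. This proves iii).

\smallskip\noindent
{\bf Step 2.} \emph{The two distances give the same lengths.} Let $\gamma\colon[a,b]\to Q$ be a curve and fix $k$. Over a sufficiently fine partition, all increments of $x_k\circ\gamma$ are smaller than $r_{k+1}$ in absolute value, so they are bounded by the corresponding $\sfd$-distances. Summing, and then taking the supremum over $k$, we get $\sfd_0(\gamma_a,\gamma_b)\leq\ell_\sfd(\gamma)$. Applying this to subcurves gives $\ell_{\sfd_0}=\ell_\sfd$.

Therefore $\sfd$ and $\sfd_0$ define the same Sobolev space and the same minimal gradients. Since $f$ is $1$-Lipschitz for $\sfd_0$, it belongs to $W^{1,p}(\X)$.

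\smallskip\noindent
{\bf Step 3.} \emph{A formula for $|Du|$.} Let $u\in W^{1,p}(\X)$ and $a\in\mathbb Q^n\setminus\{0\}$. The segments $s\mapsto t+sa$ in $Q$ have speed $\|a\|\coloneqq\max_{k\leq n}|a_1+\dots+a_k|$. By Fubini's theorem and (P3), $\bar u$ is absolutely continuous on almost every maximal segment with direction $a$, and its derivative satisfies $|\partial_au|\leq\|a\||Du|$.

We have $\int\phi\,\partial_au\,\d\lambda=-\int u\,\partial_a\phi\,\d\lambda$ for all $\phi\in C_c^\infty(\prod_{k\leq N}(0,r_k))$ and $N\geq n$. These identities determine $\partial_au$. Hence $\partial_au=\sum_ka_k\partial_ku$, where $\partial_k$ is the derivative in $t_k$. Summation by parts shows that the norm dual to $\|\cdot\|$ is $c\mapsto\sum_{k<n}|c_k-c_{k+1}|+|c_n|$. Thus
\[
V_n(u)\coloneqq\sum_{k<n}|\partial_ku-\partial_{k+1}u|+|\partial_nu|\leq|Du|.
\]
It follows that $\partial_\infty u\coloneqq\lim_n\partial_nu$ exists a.e., and that $V_n(u)$ increases to a limit $V(u)\leq|Du|$. We claim that equality holds, that is,
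\begin{equation}\label{eq:formula}
|Du|=\sum_{k\geq1}|\partial_ku-\partial_{k+1}u|+|\partial_\infty u|.
\end{equation}

Let ${\sf E}_n$ be the conditional expectation given $t_1,\dots,t_n$. Then ${\sf E}_nu$ is a classical Sobolev function on an $n$-dimensional box, with partial derivatives ${\sf E}_n\partial_ku$. A smooth function $w$ on the closed box has $\sfd_0$-asymptotic slope at most $V_n(w)$. By smooth approximation on the box, (P2) and Jensen's inequality,
\[
|D({\sf E}_nu)|\leq V_n({\sf E}_nu)\leq{\sf E}_nV(u).
\]
Since ${\sf E}_nu\to u$ and ${\sf E}_nV(u)\to V(u)$ in $L^p(\lambda)$, property (P2) gives $|Du|\leq V(u)$. This proves \eqref{eq:formula}.

\smallskip\noindent
{\bf Step 4.} \emph{Proof of} ii). By \eqref{eq:formula}, $W^{1,p}(\X)$ embeds isometrically into the separable space $L^p(\lambda)\oplus_pL^p(\lambda;\ell^1)$. Moreover, $|D(\sum_kc_kx_k)|=\sum_k|c_k|$ for finite sums, and $0\leq x_k\leq2$. Hence $(x_k)_k$ is equivalent to the unit vector basis of $\ell^1$.

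\smallskip\noindent
{\bf Step 5.} \emph{Proof of} i). Let $g$ be as in the statement. Being continuous, $g$ is itself absolutely continuous on almost every segment in the $n$-th coordinate direction. If $\phi$ is a bounded Borel function of $t_1,\dots,t_m$ and $n>m$, then \eqref{eq:Fubini}, \eqref{eq:gap} and \eqref{eq:rk} give
\[
\bigg|\int\phi\,\partial_ng\,\d\lambda\bigg|=\frac1{r_n}\bigg|\int\phi\,\Delta_ng\,\d\lambda\bigg|\leq\frac{C\sup|\phi|}{n},
\]
with $C$ depending only on $g$. Since $|\partial_ng|\leq|Dg|$, dominated convergence yields $\int\phi\,\partial_\infty g\,\d\lambda=0$. As $\phi$ and $m$ are arbitrary, $\partial_\infty g=0$. On the other hand, $\partial_kf=1$ for every $k$. Inserting both facts in \eqref{eq:formula}, we obtain \eqref{eq:oneplus}.
\end{proof}

\subsection{Optimality of the approximation theorem}
The same space shows that the constants of Section \ref{sec:defect} are sharp. It also shows that the two gradient convergences in Theorem \ref{thm:approx} cannot be required on the same set.

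\begin{proposition}\label{prop:sharp}
Let $p\in[1,\infty)$.
\begin{itemize}
\item[\rm i)] The constants $1$ and $2$ in Corollary \ref{cor:dist} are optimal. Hence so is the constant $2$ in Theorem \ref{thm:approx}.
\item[\rm ii)] On some compact metric measure space there is a Lipschitz function $f$ for which no sequence of Lipschitz functions satisfies both $|D(f-f_n)|\to0$ and $\lip_a(f_n)\to|Df|$ in $L^p$.
\end{itemize}
\end{proposition}
\begin{proof}
We keep the notation of the previous proof.

\smallskip\noindent
{\bf i)} Replacing $\sfd$ with $\Lambda\sfd$ divides all gradients by $\Lambda$. In the rescaled space, the ratio between the distance of $f$ from the Lipschitz functions and the $L^p$-norm of its defect is therefore
\[
c_\Lambda\coloneqq\inf_{g\text{ Lipschitz}}\Big(\Lambda^p\|f-g\|^p_{L^p(\lambda)}+\big\||D(f-g)|\big\|^p_{L^p(\lambda)}\Big)^{1/p},
\]
where the gradient is taken with respect to $\sfd$. The choice $g=0$ shows that $c_\Lambda\to1$ as $\Lambda\to0$.

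Now let $\phi\in C_c^\infty(0,1)$ with $0\leq\phi\leq1$. By \eqref{eq:oneplus} and an integration by parts,
\[
\int|D(f-g)|\,\d\lambda\geq1+\int\phi(t_1)\,\partial_1g\,\d\lambda=1+\int_0^1\phi+\int\phi'(t_1)(f-g)\,\d\lambda.
\]
Distinguishing whether or not $\Lambda\|f-g\|_{L^p(\lambda)}\geq2$, we get $c_\Lambda\geq1+\int_0^1\phi-2\sup|\phi'|/\Lambda$. Hence $c_\Lambda\to2$ as $\Lambda\to\infty$.

\smallskip\noindent
{\bf ii)} Equip $Q$ with $\sfd_1\coloneqq\max\{\sfd,\sfd_0/2\}$, for which $f$ is Lipschitz. Since $\sfd\leq\sfd_1\leq\sfd_0$, lengths and minimal gradients are unchanged. The points $t^{n,0}$ and $t^{n,r_n}$ lie within $r_n$ of $t$ and at distance $r_n/2$ from each other. Thus every $\sfd_1$-Lipschitz function $g$ satisfies
\[
r_n=\Delta_nf(t)\leq|\Delta_n(f-g)(t)|+\frac{r_n}2\,\Lip\big(g;B_{2r_n}(t)\big).
\]
We integrate, apply Lemma \ref{lem:curves} ii) with \eqref{eq:Fubini}, divide by $r_n$ and let $n\to\infty$. This gives
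\[
1\leq\int|D(f-g)|\,\d\lambda+\frac12\int\lip_a(g)\,\d\lambda.
\]
Along a sequence as in the statement, the right-hand side would tend to $1/2$.
\end{proof}

\subsection{Bibliographical notes}
\begin{itemize}
\item Infinite products of intervals were used to produce non-reflexive Sobolev spaces in \cite[Section 12.5]{Hei} and \cite[Proposition 44]{ACD}. The new ingredient here is the truncation of the partial sums, which almost closes the coordinate segments and changes no length.
\item The obstruction created by a single gap is familiar from slit domains, where Lipschitz functions fail to be dense because the space is not complete.
\end{itemize}

\section{Weighted Banach spaces}\label{sec:Banach}
Throughout this section $\B$ is a separable real Banach space. It has the \textbf{Radon--Nikod\'ym property} (RNP) if every $\B$-valued measure of bounded variation has a Bochner density with respect to its variation. The dual $\B^*$ has the RNP if and only if it is separable \cite{St,DU}.

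A \textbf{cylindrical function} is a function $\varphi(\xi_1,\dots,\xi_n)$, where $\xi_i\in\B^*$ and $\varphi$ is smooth, bounded and Lipschitz on $\R^n$. These functions form an algebra $\Cyl(\B)$, and their Fr\'echet differentials satisfy $\|\d g\|=\lip_a(g)$.

\subsection{Strong density of cylindrical functions}
Let $\mu$ be a finite Borel measure on $\B$. By \cite[Theorem 3.2]{Pa}, for every bounded Lipschitz function $g$ there are equi-bounded and equi-Lipschitz $g_n\in\Cyl(\B)$ such that $g_n\to g$ and $\limsup_n\|\d g_n\|\leq\lip_a(g)$ hold $\mu$-a.e. We combine this with Theorem \ref{thm:energy}, dominated convergence and a diagonal argument. For every $f\in W^{1,p}(\B,\mu)$ we obtain $f_n\in\Cyl(\B)$ such that
\begin{equation}\label{eq:cyl}
f_n\to f\quad\text{and}\quad\big(\|\d f_n\|-|Df|\big)^+\to0\quad\text{in }L^p(\mu).
\end{equation}

\begin{proposition}\label{prop:positive}
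Suppose that $\B$ has the RNP and $\B^*$ is separable. Let $\mu$ be a finite Borel measure on $\B$, let $p\in[1,\infty)$ and $f\in W^{1,p}(\B,\mu)$. Then there are $(g_n)_n\subseteq\Cyl(\B)$ and $\omega\in L^p(\mu;\B^*)$ such that
\[
g_n\to f\ \text{ in }W^{1,p}(\B,\mu),\qquad\d g_n\to\omega\ \text{ in }L^p(\mu;\B^*),\qquad\|\omega\|=|Df|\ \ \mu\text{-a.e.}
\]
\end{proposition}
\begin{proof}
{\bf Step 1.} \emph{The field $\omega$.} Take $f_n$ as in \eqref{eq:cyl}. Passing to a subsequence, we may assume that $|Df|$ and all the $\|\d f_n\|$ are bounded by one function $H\in L^p(\mu)$.

Let $D\subseteq\B$ be a countable dense $\mathbb Q$-linear subspace. Order intervals of $L^p(\mu)$ are weakly compact, also for $p=1$. Hence, along a further subsequence, $\d f_n(v)$ converges weakly in $L^p(\mu)$ for every $v\in D$. The limit is $\mathbb Q$-linear in $v$ and bounded in absolute value by $|Df|\|v\|$. It therefore has the form $\omega(v)$ for a weakly$^*$ measurable map $\omega\colon\B\to\B^*$ with $\|\omega\|\leq|Df|$. Since $\B^*$ is separable, $\omega$ is strongly measurable. Moreover,
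\begin{equation}\label{eq:weak}
\int\d f_n(V)\,\d\mu\to\int\omega(V)\,\d\mu\quad\text{for every }V\in L^q(\mu;\B).
\end{equation}
Indeed, this holds for simple $D$-valued maps, and these are dense in $L^1(H\mu;\B)$.

\smallskip\noindent
{\bf Step 2.} \emph{Vector fields with divergence take values in $\B$.} Let $\mathcal G$ be the closure of $\{(g,\d g)\mid g\in\Cyl(\B)\}$ in $L^p(\mu)\times L^p(\mu;\B^*)$, and consider a continuous linear functional that vanishes on $\mathcal G$. By \cite[Section 1.5]{CM}, it is represented by a function $h\in L^q(\mu)$ and a weakly$^*$ measurable map $V\colon\B\to\B^{**}$ with $\|V\|\in L^q(\mu)$. Thus
\begin{equation}\label{eq:div}
\int hg+\langle V,\d g\rangle\,\d\mu=0\quad\text{for every }g\in\Cyl(\B).
\end{equation}
We claim that $V\in L^q(\mu;\B)$.

Fix $\phi\in\LIP_{bs}(\B)$ and approximate it by $\phi_n\in\Cyl(\B)$ as in \eqref{eq:cyl}. The functions $\langle V,\d\phi_n\rangle$ are equi-integrable. A subsequence converges weakly in $L^1(\mu)$ to some $w$ with $|w|\leq\|V\||D\phi|$, so $w$ vanishes outside the support of $\phi$. Testing \eqref{eq:div} with $\phi_ng$ and passing to the limit, we get
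\[
\int\phi\,\langle V,\d g\rangle\,\d\mu=-\int g\,(h\phi+w)\,\d\mu\quad\text{for every }g\in\Cyl(\B).
\]
Any $\xi\in\B^*$ agrees with a cylindrical function in a neighbourhood of the support of $\phi$. Therefore
\[
\int\phi\,\langle V,\xi\rangle\,\d\mu=-\xi\bigg(\int x\,(h\phi+w)(x)\,\d\mu(x)\bigg),
\]
where the last integral is a Bochner integral in $\B$. In other words, the weak$^*$ integral $\int\phi V\,\d\mu$ belongs to $\B$.

Since $\LIP_{bs}(\B)$ is dense in $L^1(\|V\|\mu)$ and $\B$ is closed in $\B^{**}$, the measure $A\mapsto\int_AV\,\d\mu$ takes values in $\B$. Its variation is at most $\|V\|\mu$. By the RNP it has a Bochner density $\tilde V$ with respect to $\mu$. Testing with a countable dense subset of $\B^*$ gives $V=\tilde V$ a.e., which proves the claim.

\smallskip\noindent
{\bf Step 3.} \emph{Conclusion.} Take $g=f_n$ in \eqref{eq:div}. By Step 2 and \eqref{eq:weak}, we obtain $\int hf+\omega(V)\,\d\mu=0$. The Hahn--Banach theorem now shows that $(f,\omega)\in\mathcal G$.

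Hence there are $g_n\in\Cyl(\B)$ with $g_n\to f$ and $\d g_n\to\omega$ in $L^p$. Since $|D(g_n-g_m)|\leq\|\d g_n-\d g_m\|$, the sequence is Cauchy in $W^{1,p}(\B,\mu)$, and its limit is $f$. Finally, $|Dg_n|\leq\|\d g_n\|$ gives $|Df|\leq\|\omega\|$ in the limit.
\end{proof}

\subsection{Spaces with non-separable dual}
Here the role of the gap is played by two very close parallel segments, along which a Sobolev function has different slopes.

\begin{proposition}\label{prop:dual}
Suppose that $\B^*$ is not separable. Then there is a compactly supported probability measure $\mu$ on $\B$ such that $\Hs(\B,\mu)\neq W^{1,p}(\B,\mu)$ for every $p\in[1,\infty)$.
\end{proposition}
\begin{proof}
{\bf Step 1.} \emph{A Cantor set of functionals.} Write $\B=Y\oplus\R u$, where $Y$ is a closed hyperplane and $\|u\|=1$. Since $Y^*$ is not separable, its unit ball contains an uncountable set $S$ with mutual distances larger than some $\delta>0$. The ball is weakly$^*$ compact and metrizable, and we fix a metric for this topology. Discarding countably many points, we may assume that $S$ has no weakly$^*$ isolated point.

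Every non-empty relatively weakly$^*$ open subset of $S$ then contains two functionals that differ by more than $\delta$ at some unit vector. Starting from $U_\varnothing=S$, we can therefore attach to each finite binary word $a$ a unit vector $v_a\in Y$ and non-empty relatively open sets $U_{a0},U_{a1}\subseteq U_a$, of weak$^*$ diameter at most $2^{-|a|}$, such that
\[
\xi(v_a)-\xi'(v_a)>\delta\quad\text{for all }\xi\in U_{a0}\text{ and }\xi'\in U_{a1}.
\]
For $\sigma\in\Sigma\coloneqq\{0,1\}^\N$, let $\xi_\sigma$ be the unique common point of the weak$^*$ closures of the sets $U_{\sigma_1\dots\sigma_n}$. The map $\sigma\mapsto\xi_\sigma$ is weakly$^*$ continuous. Put $v_n(\sigma)\coloneqq v_{\sigma_1\dots\sigma_{n-1}}$. If $\sigma'$ is obtained from $\sigma$ by changing the $n$-th digit, then
\begin{equation}\label{eq:flip}
v_k(\sigma')=v_k(\sigma)\ \text{ for }k\leq n,\qquad\big|(\xi_\sigma-\xi_{\sigma'})(v_n(\sigma))\big|\geq\delta.
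\end{equation}

\noindent
{\bf Step 2.} \emph{The measure and the function.} Take the cube $Q$ with $r_{n+1}=3^{-n}r_n$. The function $h(\sigma)\coloneqq\sum_n\sigma_nr_{n+1}$ is continuous and injective on $\Sigma$. Define the continuous map
\[
\Phi\colon\Sigma\times Q\to\B,\qquad\Phi(\sigma,t)\coloneqq h(\sigma)u+\sum_nt_nv_n(\sigma).
\]
Let $C$ be its image, and let $\mu$ be the pushforward of the product of the fair coin-tossing measure and $\lambda$.

Each $x\in C$ has a unique expression $x=y+h(\sigma)u$ with $y\in Y$, and $(y,\sigma)$ depends continuously on $x$. Hence $f(x)\coloneqq\xi_\sigma(y)$ is continuous on $C$. Along any curve in $C$ the parameter $\sigma$ is constant. Lemma \ref{lem:curves} i), with $L=1$, thus gives $f\in W^{1,p}(\B,\mu)$.

\smallskip\noindent
{\bf Step 3.} \emph{The lower bound.} Let $g$ be $L$-Lipschitz and fix $n$. Let $J(\sigma,t)$ be the increment of $f-g$ along the unit-speed segment $[0,r_n]\ni s\mapsto\Phi(\sigma,t^{n,s})$. The increment of $f$ along this segment is $r_n\xi_\sigma(v_n(\sigma))$. With $\sigma'$ as in \eqref{eq:flip}, we have
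\[
\|\Phi(\sigma,t)-\Phi(\sigma',t)\|\leq r_{n+1}+2\sum_{k>n}r_k\leq4r_{n+1}\quad\text{for every }t\in Q.
\]
It follows that $|J(\sigma,t)-J(\sigma',t)|\geq\delta r_n-8Lr_{n+1}$. The map $\sigma\mapsto\sigma'$ preserves the measure. Integrating, and using Lemma \ref{lem:curves} ii) with \eqref{eq:Fubini}, we obtain
\[
\delta r_n-8Lr_{n+1}\leq2r_n\int|D(f-g)|\,\d\mu.
\]
Dividing by $r_n$ and letting $n\to\infty$ gives $\|f-g\|_{W^{1,p}(\B,\mu)}\geq\delta/2$.
\end{proof}

\subsection{Spaces without the Radon--Nikod\'ym property}
In the remaining case we imitate Theorem \ref{thm:example} inside $\B$. Each truncated partial sum is replaced by a small, rapidly oscillating curve, whose velocities are the differences of a bounded martingale. We first construct the martingale, together with operators that isolate its differences.

Below, partitions are finite, are understood up to null sets, and consist of sets of positive measure. The \textbf{children} of $A\in\mathcal P_{k-1}$ are the elements of $\mathcal P_k$ contained in $A$.

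\begin{lemma}[A martingale with separated differences]\label{lem:mart}
Suppose that $\B^*$ is separable and $\B$ fails the RNP. Then there are $\delta>0$, a probability space $(K,\mathbb P)$ with successively finer partitions $\mathcal P_0=\{K\},\mathcal P_1,\dots$, and, for every $k\geq1$, a map $e_k\colon\mathcal P_k\to\B$, a four-dimensional subspace $W_k\subseteq\B$ and a linear operator $R_k$ of norm at most $1$ from $\B$ to a normed space, such that:
\begin{itemize}
\item[\rm a)] $\sum_{A'}\mathbb P(A')\,e_k(A')=0$, where $A'$ ranges over the children of any given $A\in\mathcal P_{k-1}$;
\item[\rm b)] $\|\sum_{k=m}^ne_k(A_k)\|\leq3$ whenever $A_k\in\mathcal P_k$ and $A_m\supseteq\dots\supseteq A_n$;
\item[\rm c)] $R_k$ vanishes on $W_j$ and on the values of $e_j$, for every $j\neq k$;
\item[\rm d)] $R_k$ is injective on $W_k$, and $\|R_ke_k(A)\|\geq\delta$ for every $A\in\mathcal P_k$.
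\end{itemize}
\end{lemma}
\begin{proof}
{\bf Step 1.} \emph{The probability space.} Let $\nu$ be a $\B$-valued measure of bounded variation with no Bochner density with respect to $|\nu|$. We apply the scalar Radon--Nikod\'ym theorem to $\xi\circ\nu$, for $\xi$ in a countable dense $\mathbb Q$-linear subspace of $\B^*$. This produces a weakly$^*$ measurable map $Z$ into the unit ball of $\B^{**}$ such that $\nu=Z|\nu|$ in the weak$^*$ sense.

That ball is weakly$^*$ compact and metrizable. The function $\dist(\cdot,\B)$ is Borel on it, being a countable infimum of lower semicontinuous functions. If $Z\in\B$ a.e., Pettis' measurability theorem would make $Z$ a Bochner density. Hence, for some $\delta>0$, the measure $Z_\#|\nu|$ gives positive mass to a weakly$^*$ compact set $K$ on which $\dist(\cdot,\B)>2\delta$.

Let $\mathbb P$ be the normalized restriction of $Z_\#|\nu|$ to $K$. If $A\subseteq K$ is Borel and $\mathbb P(A)>0$, the weak$^*$ mean
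\[
M(A)\coloneqq\frac1{\mathbb P(A)}\int_Az\,\d\mathbb P(z)
\]
is a multiple of $\nu(Z^{-1}(A))$. It therefore lies in the unit ball of $\B$.

\smallskip\noindent
{\bf Step 2.} \emph{The recursion.} Together with $W_k$ and $\mathcal P_k$ we construct finite subsets $\Xi_k$ of the unit ball of $\B^*$. We also construct bounded finite-rank projections $\Pi_k$ on $\B$, where $\ker\Pi_k$ is the common kernel of $\Xi_1\cup\dots\cup\Xi_k$. Set $\Pi_0\coloneqq0$.

At stage $k\geq1$, let $F_k$ be the finite-dimensional space spanned by all $W_j$, $\Pi_j(\B)$ and $M(A)$, with $j<k$ and $A\in\mathcal P_j$. Since $\B$ is infinite-dimensional, there is a four-dimensional space $W_k\subseteq\ker\Pi_{k-1}$ with $W_k\cap F_k=\{0\}$.

For every $z\in K$, the restriction of $z$ to the annihilator $F_k^\perp\subseteq\B^*$ has norm $\dist(z,F_k)>2\delta$. By compactness of $K$, there is a finite subset $\Xi_k$ of the unit ball of $F_k^\perp$ such that
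\begin{equation}\label{eq:Xi}
\max_{\xi\in\Xi_k}\langle z,\xi\rangle>2\delta\quad\text{for every }z\in K.
\end{equation}
We enlarge $\Xi_k$, within that ball, so that it also separates the points of $W_k$. Next we choose $\Pi_k$. By the condition on its kernel, there is $C_k>0$ such that
\[
\|\Pi_ky\|\leq C_k\max\big\{|\xi(y)|\;\big|\;\xi\in\Xi_1\cup\dots\cup\Xi_k\big\}\quad\text{for every }y\in\B.
\]
Let $\mathcal P_k$ be a refinement of $\mathcal P_{k-1}$ such that each of these functionals oscillates by at most $\min\{\delta,2^{-k}/C_k\}$ on every element of $\mathcal P_k$. For $A\in\mathcal P_k$ with parent $\hat A\in\mathcal P_{k-1}$, define
\[
e_k(A)\coloneqq({\rm id}-\Pi_{k-1})\big(M(A)-M(\hat A)\big),\qquad R_ky\coloneqq(\xi(y))_{\xi\in\Xi_k}\in\ell^\infty(\Xi_k).
\]

\noindent
{\bf Step 3.} \emph{Verification.} Property a) follows from linearity. For $k\geq2$ the oscillation bound gives $\|\Pi_{k-1}(M(A)-M(\hat A))\|\leq2^{1-k}$. These errors sum to at most $1$, and the remaining terms telescope to a vector of norm at most $2$. This proves b).

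The space $W_j$ and the values of $e_j$ lie in $F_k$ if $j<k$, and in $\ker\Pi_{j-1}\subseteq\ker R_k$ if $j>k$. This proves c). Finally, $R_k$ is injective on $W_k$ by construction, and $R_ke_k(A)=R_kM(A)$ because $R_k$ vanishes on $F_k$. Thus d) follows from \eqref{eq:Xi} and the oscillation bound.
\end{proof}

\begin{proposition}\label{prop:RNP}
Suppose that $\B^*$ is separable and $\B$ fails the RNP. Then there is a compactly supported probability measure $\mu$ on $\B$ such that $\Hs(\B,\mu)\neq W^{1,p}(\B,\mu)$ for every $p\in[1,\infty)$.
\end{proposition}
\begin{proof}
We use the objects of Lemma \ref{lem:mart}.

\smallskip\noindent
{\bf Step 1.} \emph{Oscillating curves.} We recursively choose numbers $r_k$, curves $\alpha_k\colon[0,2]\to\B$, and finite partitions $\mathcal I_k$ of $[0,2]$ into intervals labelled by elements of $\mathcal P_k$. We start from $r_1=1$ and $\mathcal I_0=\{[0,2]\}$, with label $K$.

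Given $r_k$ and $\mathcal I_{k-1}$, cut each interval of $\mathcal I_{k-1}$ into pieces of length at most $2^{-k}r_k/6$. If the interval has label $A$, cut each piece into subintervals labelled by the children $A'$ of $A$, with lengths proportional to $\mathbb P(A')$. These subintervals form $\mathcal I_k$, and we call $D_k$ the set of their endpoints.

Let $\beta_k$ be the piecewise affine curve that starts at $0$ and has velocity $e_k(A')$ on the intervals labelled $A'$. By a), it vanishes at the ends of every piece. By b), its speed is at most $3$. Hence $\sup\|\beta_k\|\leq2^{-k-1}r_k$.

When $s$ and $s'$ range over two fixed intervals of $\mathcal I_k$, the vector $R_k\beta_k(s)-R_k\beta_k(s')$ stays in a linear subspace of dimension at most three. Finitely many such subspaces cannot cover the four-dimensional space $R_kW_k$. We can thus choose $w_k\in W_k$, with $\|w_k\|\leq\min\{\delta/2,2^{-k-2}r_k\}$, such that $R_kw_k$ lies in none of them. The curve $\alpha_k(s)\coloneqq\beta_k(s)+sw_k$ then satisfies
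\begin{equation}\label{eq:alpha}
\sup\|\alpha_k\|\leq2^{-k}r_k,\qquad R_k\alpha_k\text{ is injective},\qquad\|R_k\alpha_k'\|\geq\delta/2\ \text{ outside }D_k.
\end{equation}
We complete the stage by setting $r_{k+1}\coloneqq\min\{r_k/3,\,2^{-k}/\#D_k\}$.

\smallskip\noindent
{\bf Step 2.} \emph{The function.} On the resulting cube $Q$, define the continuous map
\[
\Phi(t)\coloneqq\sum_{k\geq1}\alpha_k(x_k(t)).
\]
By c) we have $R_k\Phi=R_k\alpha_k\circ x_k$. Hence $\Phi$ is injective by \eqref{eq:alpha}, and it is a homeomorphism onto a compact set $C\subseteq\B$. Put $f\coloneqq x_\infty\circ\Phi^{-1}$.

Let $\gamma\colon[0,1]\to C$ be a curve, fix $k$, and set $s\coloneqq x_k\circ\Phi^{-1}\circ\gamma$. List $s(0)$, the points of $D_k$ between $s(0)$ and $s(1)$, and $s(1)$ in monotone order as $s_0,\dots,s_m$. Since $s$ is continuous, it takes these values at successive times. Therefore
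\[
\ell(\gamma)\geq\ell(R_k\gamma)\geq\sum_{i=1}^m\|R_k\alpha_k(s_i)-R_k\alpha_k(s_{i-1})\|\geq\frac\delta2\,|s(1)-s(0)|.
\]
Letting $k\to\infty$, we get $|f(\gamma_1)-f(\gamma_0)|\leq2\ell(\gamma)/\delta$. By Lemma \ref{lem:curves} i), $f$ is a Sobolev function for every finite measure on $C$.

\smallskip\noindent
{\bf Step 3.} \emph{The measure.} Call an index $k$ \textbf{bad} for $t\in Q$ if the interval $[x_k(t),x_{k+1}(t)]$ meets $D_k$. Since $t_1$ is uniform on $[0,1]$, the law of $x_k$ has density at most $1$. Hence $k$ is bad with probability at most $r_{k+1}\#D_k\leq2^{-k}$. The number $b(t)$ of bad indices is therefore $\lambda$-integrable. Define
\[
G\coloneqq4+3b,\qquad\mu\coloneqq\Phi_\#(G\lambda).
\]

Fix $n\leq N$ and a point $t$ with $x_k(t)\notin D_k$ for $n\leq k\leq N$. Let $A_k$ be the label of the interval of $\mathcal I_k$ containing $x_k(t)$. If $k<N$ is not bad, then $x_{k+1}(t)$ lies in that same interval, and so $A_{k+1}\subseteq A_k$. The bad indices thus split $\{n,\dots,N\}$ into at most $1+b(t)$ blocks, and b) applies to each block. We obtain
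\[
\bigg\|\sum_{k=n}^N\alpha_k'(x_k(t))\bigg\|\leq3\big(1+b(t)\big)+\sum_k\|w_k\|\leq G(t).
\]

On a segment $s\mapsto t^{n,s}$, this estimate holds at all but finitely many points. Integrating it and letting $N\to\infty$, we see that the curve $\gamma^t_s\coloneqq\Phi(t^{n,s})$ satisfies
\[
\|\gamma^t_{s'}-\gamma^t_s\|\leq\int_s^{s'}G(t^{n,\tau})\,\d\tau\quad\text{for }0\leq s\leq s'\leq r_n.
\]
For $\lambda$-a.e.\ $t$ this curve is thus absolutely continuous, with metric speed at most $G(t^{n,s})$. By \eqref{eq:Fubini},
\begin{equation}\label{eq:bary}
\int\!\!\!\int_{\gamma^t}\rho\,\d s\,\d\lambda(t)\leq r_n\int\rho\,\d\mu\quad\text{for every Borel }\rho\geq0.
\end{equation}

\noindent
{\bf Step 4.} \emph{The lower bound.} The increment of $f$ along $\gamma^t$ is $r_n$. By \eqref{eq:alpha}, the endpoints of $\gamma^t$ are at distance at most $2\sum_{k\geq n}2^{-k}r_k\leq2^{2-n}r_n$. If $g$ is $L$-Lipschitz, then Lemma \ref{lem:curves} ii) and \eqref{eq:bary} give
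\[
r_n\big(1-2^{2-n}L\big)\leq r_n\int|D(f-g)|\,\d\mu.
\]
Letting $n\to\infty$, we find $\int|D(f-g)|\,\d\mu\geq1$. By H\"older's inequality, $f\notin\Hs(\B,\mu)$. Normalizing $\mu$ does not affect this conclusion.
\end{proof}

\subsection{Proof of the equivalence}
\begin{theorem}[Strong density on weighted Banach spaces]\label{thm:Banach}
Let $\B$ be a separable Banach space and $p\in[1,\infty)$. The following conditions are equivalent.
\begin{itemize}
\item[\rm i)] Both $\B$ and $\B^*$ have the Radon--Nikod\'ym property.
\item[\rm ii)] $\Cyl(\B)$ is dense in norm in $W^{1,p}(\B,\mu)$ for every finite Borel measure $\mu$.
\item[\rm iii)] For every boundedly-finite Borel measure $\mu$,
\[
\Hs(\B,\mu)=H^{1,p}(\B,\mu)=W^{1,p}(\B,\mu)=B^{1,p}(\B,\mu)=N^{1,p}(\B,\mu).
\]
\item[\rm iv)] $\Hs(\B,\mu)=W^{1,p}(\B,\mu)$ for every compactly supported probability measure $\mu$.
\end{itemize}
\end{theorem}
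\begin{proof}
Proposition \ref{prop:positive} gives i)$\Rightarrow$ii). Multiplying by a cut-off function gives ii)$\Rightarrow$iv), and iii)$\Rightarrow$iv) is trivial. Propositions \ref{prop:dual} and \ref{prop:RNP} give iv)$\Rightarrow$i).

It remains to prove i)$\Rightarrow$iii). By \eqref{eq:four}, we must show that any $f\in W^{1,p}(\B,\mu)$ lies in $\Hs(\B,\mu)$. Let $\psi_R(x)\coloneqq\min\{1,(R+1-\|x\|)^+\}$. By (P1), $\psi_Rf\to f$ in $W^{1,p}(\B,\mu)$ as $R\to\infty$.

Fix $R$, and let $\mu'$ be the restriction of $\mu$ to $B_{R+2}(0)$. Then $f\in W^{1,p}(\B,\mu')$, and we take $g_n$ from Proposition \ref{prop:positive} for the measure $\mu'$. The functions $\psi_Rg_n\in\LIP_{bs}(\B)$ converge to $\psi_Rf$ in $L^p(\mu)$. They form a Cauchy sequence in $W^{1,p}(\B,\mu)$, because
\[
\lip_a\big(\psi_R(g_n-g_m)\big)\leq\1_{B_{R+2}(0)}\big(\|\d g_n-\d g_m\|+|g_n-g_m|\big).
\]
Hence $\psi_Rf\in\Hs(\B,\mu)$ for every $R$, and so $f\in\Hs(\B,\mu)$.
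\end{proof}

\begin{remark}{\rm
Even for $p>1$, the positive part of Theorem \ref{thm:Banach} does not follow from the reflexivity criterion of \cite{AILP}. Let $(v_n)_n$ be dense in the unit sphere of $\B$, and let $\mu$ be the law of $\sum_nt_nv_n$ under $\lambda$. Lemma \ref{lem:curves} gives $|\xi(v_n)|\leq\int|D\xi|\,\d\mu\leq\|\xi\|$ for all $\xi\in\B^*$ and all $n$. Hence $\B^*$ embeds isomorphically into $W^{1,p}(\B,\mu)$. The James space \cite{Ja} satisfies i) and is not reflexive. In that case $W^{1,p}(\B,\mu)$ is not reflexive, and yet \eqref{eq:five} holds.}
\end{remark}

\subsection{Bibliographical notes}
\begin{itemize}
\item Studying the closure of the graph of the differential through vector fields with divergence goes back to \cite{BBS} in $\R^n$. For reflexive Banach spaces see \cite{Sav,PR}. Step 2 of Proposition \ref{prop:positive} is what replaces reflexivity here.
\item Step 1 of Proposition \ref{prop:dual} is a classical Cantor scheme. Much stronger versions are due to Stegall \cite{St}.
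\item Lemma \ref{lem:mart} is in the spirit of Bourgain's work on dentability and finite-dimensional decompositions \cite{Bou}. We included a proof because we need this particular form.
\end{itemize}

\end{document}
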